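\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\title{Exotic cotangent bundles with standard Fukaya category}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\inn}{\operatorname{int}}

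\begin{document}

\begin{abstract}
Let $N$ be a spherical $3$-manifold whose fundamental group has order at
least five. We construct infinitely many inequivalent Weinstein structures on
its cotangent bundle, all with the standard almost complex structure and the
standard wrapped Fukaya category. They are distinguished by the two-loop term
of perturbative Chern--Simons theory, which we show to be invariant under
Floer-theoretic isomorphisms of Lagrangians.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

This article asks how much of Lagrangian Floer theory is lost when one keeps
only the Fukaya category. Cieliebak, Fukaya and Latschev \cite{CFL} propose to
collect the holomorphic curves of genus $g$ with $\ell$ boundary components on
a Lagrangian $L$ into a Maurer--Cartan element $\{\mathfrak m_{\ell,g}\}$ of an
$\mathrm{IBL}_\infty$-algebra. The term $\mathfrak m_{1,0}$ is the
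$A_\infty$-structure. In line with the ideas of Witten \cite{Wit} and Fukaya
\cite{Fuk}, constant curves should contribute the ribbon graph integrals of
perturbative Chern--Simons theory on $L$; this part has since been constructed
by Cieliebak and Volkov \cite{CV}. One would like to know whether the
multi-loop integrals can tell symplectic manifolds apart when the Fukaya
category cannot. We show that they can. The graph responsible is the theta
graph, thickened to a pair of pants.

\medskip
{\bf The main result. }
For a Weinstein domain $X$ with $c_1(X)=0$, we write $\W(X)$ for the category
of twisted complexes over its $\Z$-graded wrapped Fukaya category, with integer
coefficients. Two Liouville domains are {\em deformation equivalent} if some
diffeomorphism makes their Liouville structures homotopic.

\begin{thm}\label{thm:main}
Let $N$ be a spherical $3$-manifold with $|\pi_1N|\ge5$. Then there exist
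Weinstein domains $X_1,X_2,\dots$ with the following properties.
\begin{enumerate}[\rm (a)]
\item Each $X_j$ is diffeomorphic to the disk cotangent bundle $D^*N$, by a map
respecting the homotopy classes of almost complex structures.
\item Each $\W(X_j)$ is quasi-equivalent to $\W(D^*N)$.
\item The completion of $X_j$ contains no closed Lagrangian with finite
fundamental group. In particular, it is not symplectomorphic to $T^*N$.
\item No two of the $X_j$ are deformation equivalent.
\end{enumerate}
\end{thm}

The $X_j$ can be taken to be Stein domains \cite{CE}. Since symplectic
cohomology is the Hochschild cohomology of $\W$ \cite{Gan,CDGG}, they all have
the symplectic cohomology ring of $T^*N$.

Some inequivalent Weinstein manifolds with the same $\W$ were known before.
Cotangent bundles of certain exotic spheres are detected by framed bordism
\cite{AbExotic}, and subflexible manifolds by twisted coefficients \cite{MS}.
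The closest precedent is the pair $T^*L(7,1)$, $T^*L(7,2)$. These have the same
category \cite{KL}, and Abouzaid and Kragh \cite{AK} distinguish them by
torsion, which is the one-loop term of Chern--Simons theory.
Theorem~\ref{thm:main} gives infinite families, and it applies for example to
$L(6,1)$, whose Whitehead group is zero. To our knowledge, it is the first
case in which a finite type invariant of $3$-manifolds separates symplectic
manifolds with the same Fukaya category.

\medskip
{\bf The two-loop invariant of a Lagrangian. }
Let $\pi$ be a finite group. A {\em $\pi$-sphere} is an oriented integral
homology $3$-sphere $\Sigma$ with a free action of $\pi$. In \S\ref{sec:theta}
we associate to it an element $\Theta(\Sigma)$ of a finite dimensional
$\Q$-vector space $\cA(\pi)$. This is a version of the two-loop invariant of
\cite{AxS,BC}, in the equivariant form studied by Kodani and Watanabe
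\cite{KW}, taken modulo the terms that depend on a framing.

A {\em $\pi$-domain} is a connected $6$-dimensional Liouville domain $Z$ with a
free $\pi$-action preserving the Liouville form, such that $c_1(Z/\pi)=0$. The
following theorem, proved in \S\ref{sec:inv}, is the source of the rigidity in
Theorem~\ref{thm:main}.

\begin{thm}\label{thm:inv}
Let $\Sigma,\Sigma'$ be $\pi$-invariant Lagrangian integral homology spheres in
a $\pi$-domain $Z$. Suppose that $\Sigma$ has intersection number zero with
every class in $H_3(Z)$. If $\Sigma$ and $\Sigma'$ are isomorphic up to shift
in the Fukaya category of $Z$ over $\Z$, then
$\Theta(\Sigma)=\pm\Theta(\Sigma')$.
\end{thm}

The isomorphism need not be equivariant. A one-loop counterpart, for
Reidemeister torsion, is due to Kim \cite{Kim}. Note that
Theorem~\ref{thm:inv} compares Lagrangians inside one manifold. An abstract
equivalence between the categories of two manifolds need not preserve $\Theta$,
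and this is what we exploit.

The idea of the proof is that a holomorphic hexagon in $Z\times Z^-$, with
sides alternately on $\Sigma\times\Sigma$ and on the diagonal, unfolds to a
pair of pants in $Z$ with boundary on $\Sigma$. We attach handles to
$Z\times Z^-$ so that the graphs of the elements of $\pi$ become closed
Lagrangians. Then we recover $\Theta$ from the endomorphism ring of a mapping
cone. In this way the only Floer theory we need is that of disks in exact
manifolds.

\medskip
{\bf The plus construction. }
In \S\ref{sec:plus} we realize Quillen's plus construction by Weinstein
domains. Given a $\pi$-sphere $\Sigma$ with an equivariant map of degree one to
$S^3=\wt N$, we modify $D^*(\Sigma/\pi)$ so as to kill the perfect group
$\pi_1\Sigma$ in the wrapped Fukaya category. The result has the topology and
the category of $D^*N$. The Lagrangian $\Sigma/\pi$ is cut in the process, but
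it reappears when one handle is attached, and so Theorem~\ref{thm:inv} still
applies. A surgery formula proved in \S\ref{sec:surgery} shows that $\Theta$
takes infinitely many values on such $\Sigma$. These results are combined in
\S\ref{sec:proof}.

\begin{rem}
(1) The method gives no information for $S^3$, $\mathbb{RP}^3$, $L(3,1)$ and
$L(4,1)$, although the construction of \S\ref{sec:plus} applies to them.

(2) Part (c) of Theorem~\ref{thm:main} concerns arbitrary symplectomorphisms.
Part (d) rules out those symplectomorphisms between completions which preserve
the Liouville forms at infinity. We do not treat the others.

(3) We neither construct nor use the all-genus structure of
\cite[Conjecture 1.12]{CFL}. It serves only as motivation.
\end{rem}

\section{The two-loop invariant}\label{sec:theta}

In this section we define $\Theta$ in two ways and show that they agree. The
first is suited to Floer theory and the second to computation. Expressing such
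invariants by cup products is an idea of Kuperberg and Thurston \cite{KT}. Here
and in \S\ref{sec:surgery}, chains and cochains are singular with rational
coefficients.

Set
$$
  I:=\Bigl\{a\in\Q^\pi\;\Bigm|\;\sum_ga_g=0\Bigr\}.
$$
A cubic form on $I$ is called {\em diagonal} if it equals $\sum_gc_ga_g^3$ for
some $c_g\in\Q$. We denote by $\cA(\pi)$ the space of cubic forms on $I$ modulo
diagonal ones.

Let $\Sigma$ be a $\pi$-sphere. The action preserves the orientation by the
Lefschetz fixed point theorem. The graphs
$$
  \Gamma_g:=\{(x,gx)\}\subset\Sigma^2:=\Sigma\times\Sigma,\qquad g\in\pi,
$$
are disjoint and all represent the same nonzero homology class. Let $\Gamma$ be
their union. Since $H^2(\Sigma^2)=0$, evaluation on the meridian $2$-spheres of
the $\Gamma_g$ gives an isomorphism
\begin{equation}\label{eq:I}
  H^2(\Sigma^2\setminus\Gamma)\cong I.
\end{equation}

\medskip
{\bf Caps. }
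Let $\nu_g$ be disjoint closed tubular neighbourhoods of the $\Gamma_g$, so
that $\p\nu_g\cong\Sigma\times S^2$. A {\em cap} for $\Gamma_g$ is a compact
orientable $6$-manifold $K_g$ with boundary $\p\nu_g$, together with a class
$\kappa_g\in H^2(K_g)$ of value $1$ on the meridian. Caps exist, because
$\Sigma$ bounds an oriented $4$-manifold. Given caps for all $g$, consider the
closed manifold
$$
  P:=\Bigl(\Sigma^2\setminus\bigcup_g\inn\nu_g\Bigr)\cup\bigcup_gK_g,
$$
oriented like $\Sigma^2$. By \eqref{eq:I} and the Mayer--Vietoris sequence, for
each $a\in I$ there is a unique class $\omega_a\in H^2(P)$ which restricts to
$a_g\kappa_g$ on every $K_g$.

\begin{defn}\label{def:theta}
The invariant $\Theta(\Sigma)\in\cA(\pi)$ is the class of the cubic form
$a\mapsto\la\omega_a^3,[P]\ra$.
\end{defn}

{\bf Propagators. }
A {\em propagator} for $\Sigma$ consists of
\begin{itemize}
\item disjoint open neighbourhoods $O_g$ of the $\Gamma_g$;
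\item $2$-cocycles $\theta_g$ on $O_g\setminus\Gamma_g$ of value $1$ on the
meridian;
\item $2$-cocycles $\eta_a$ on $\Sigma^2\setminus\Gamma$, for $a\in I$, with
$\eta_a=a_g\theta_g$ on $O_g\setminus\Gamma_g$.
\end{itemize}
Propagators exist by \eqref{eq:I}. A {\em truncated fundamental chain} is a
chain $c$ in $\Sigma^2\setminus\Gamma$ such that $c+\sum_gz_g$ is a fundamental
cycle of $\Sigma^2$ for some chains $z_g$ in $O_g$.

\begin{lem}\label{lem:def}
For any caps, any propagator and any truncated fundamental chain $c$, the
function
$$
  a\longmapsto\la\omega_a^3,[P]\ra-\la\eta_a\cup\eta_a\cup\eta_a,c\ra
$$
is a diagonal form. In particular, $\Theta(\Sigma)$ does not depend on the
caps.
\end{lem}

\begin{proof}
Shrinking the $\nu_g$ changes neither $P$ nor $\omega_a$, so we may assume that
$\nu_g$ lies in $O_g$ and misses $c$. Set
$O'_g:=(O_g\setminus\inn\nu_g)\cup K_g\subset P$. The classes of $\theta_g$ and
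$\kappa_g$ agree on $\p\nu_g$. Hence $\theta_g$ extends from
$O_g\setminus\inn\nu_g$ to a cocycle $\theta'_g$ on $O'_g$ which represents
$\kappa_g$ on $K_g$. The cochains $\eta_a$ and $a_g\theta_g'$ together define a
cocycle on the chains subordinate to the cover of $P$ by
$\Sigma^2\setminus\bigcup\inn\nu_g$ and the $O_g'$. It represents $\omega_a$.

Up to a boundary, $z_g$ is the sum of a fundamental chain of
$(\nu_g,\p\nu_g)$ and a chain in $O_g\setminus\inn\nu_g$. Replace the first
summand by a fundamental chain of $K_g$ with the same boundary, and call the
result $z'_g$. Then $c+\sum z_g'$ represents $[P]$, so that
\[
  \la\omega_a^3,[P]\ra=\la\eta_a^3,c\ra+\sum_ga_g^3\,\la(\theta'_g)^3,z'_g\ra.
  \qedhere
\]
\end{proof}

\section{A surgery formula}\label{sec:surgery}

Fix a spherical $3$-manifold $N=S^3/\pi$. We call a $\pi$-sphere
{\em admissible} if it has an equivariant map of degree one to $S^3$. This
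section is devoted to the following statement.

\begin{prop}\label{prop:infinite}
If $|\pi|\ge5$, then $\Theta$ takes infinitely many values on admissible
$\pi$-spheres.
\end{prop}

We compute the change of $\Theta$ under two Borromean surgeries by the
cut-and-paste method of \cite{KT,Les}. The formula we obtain is a case, modulo
diagonal forms, of the one conjectured in \cite{KW}.

Fix three distinct elements $g_1,g_2,g_3\in\pi$ and an integer $m$. In each of
three disjoint balls in $N$, choose a link $\alpha_i\cup\beta_i$ with linking
number $m$. Join the $\alpha_i$ by a tripod, and the $\beta_i$ by a second
tripod disjoint from the first, each meeting each ball in one arc. Let $A$ and
$B$ be disjoint regular neighbourhoods of the two resulting graphs. They are
handlebodies of genus $3$, and each of them lies in the interior of a ball. By
choosing the homotopy classes of the legs, we arrange that for suitable lifts
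$\wt A,\wt B\subset S^3$ the lifted curves satisfy
\begin{equation}\label{eq:lk}
  \lk(g\alpha_i,\beta_j)=
  \begin{cases} m&\text{if $i=j$ and $g=g_i$,}\\ 0&\text{otherwise.}\end{cases}
\end{equation}

The $3$-torus has a Heegaard splitting of genus $3$, which we write as
$A'\cup-A$ and also as $B'\cup-B$. Each handlebody maps isomorphically onto
$H_1(T^3;\Z)$. So the maps from $H_1(\p A;\Z)$ to $H_1(A;\Z)$ and to
$H_1(A';\Z)$ have the same kernel, and likewise for $B$.

For $S\subset\{A,B\}$, let $\Sigma_S$ be obtained from $S^3$ by replacing all
lifts of the handlebodies in $S$ by their primed versions. By the
Mayer--Vietoris sequence, $\Sigma_S$ is a $\pi$-sphere. It is admissible: the
identity of the common part extends by mapping $A'$ and $B'$ into the balls
containing $A$ and $B$.

\begin{prop}\label{prop:surgery}
In $\cA(\pi)$ we have
$$
  \Theta(\Sigma_{\{A,B\}})-\Theta(\Sigma_{\{A\}})-\Theta(\Sigma_{\{B\}})
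  +\Theta(\Sigma_\emptyset)=\pm6m^3\,\tau,
$$
where
$$
  \tau(a):=\sum_{u,v\in\pi}\Bigl(\prod_{i=1}^3a_{ug_iv}
  +\prod_{i=1}^3a_{ug_i^{-1}v}\Bigr).
$$
\end{prop}

\begin{proof}
We will construct one propagator that serves for all four manifolds. Let $H$
range over the lifts of $A$ and $B$. Write $H'$ for the replacement of $H$, and
$\wh H:=H'\cup-H\cong T^3$. Set
$$
  \cN:=S^3\cup\bigcup_HH',\qquad
  \cP:=\bigcup_S\Sigma_S^2\subset\cN\times\cN,
$$
and let $\Gamma_g\subset\cP$ now denote the graph of $g$ on $\cN$. The set
$\cN_0:=S^3\setminus\bigcup H$ is connected and $\pi$-invariant. Fix a point
$p\in\cN_0$.

Choose invariant metrics on $S^3$ and on the $H'$ which agree on the surfaces
$\p H$ and are products near them. The tangent bundles of the $\Sigma_S$ fit
together to an oriented vector bundle over $\cN$. For small $\eps>0$, let
$O_g\subset\cP$ consist of the pairs $(x,y)$ that lie in some $\Sigma_S^2$ and
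satisfy $d(gx,y)<\eps$ there. Because of the product collars, the short
geodesic from $gx$ to $y$ does not depend on $S$. Therefore $O_g$ deformation
retracts to $\Gamma_g$. Pulling back the Thom class by the initial velocity of
this geodesic, we obtain a class in $H^3(\cP,\cP\setminus\Gamma_g)$ which
restricts to the Thom class of $\Gamma_g$ in each $\Sigma_S^2$. Represent it by
a cocycle $U_g$ vanishing on all simplices that miss $\Gamma_g$.

\medskip
{\bf Claim 1. }{\em We have
$H_2(\cP)=(H_2(\cN)\times p)\oplus(p\times H_2(\cN))$, and $\sum_ga_gU_g$ is
exact on $\cP$ for every $a\in I$.}

\smallskip
The sequence of the pair $(\cN,S^3)$ gives
$$
  H_1(\cN)=0,\qquad H_2(\cN)=\bigoplus_HH_2(\wh H),\qquad
  H_3(\cN)=\Q[S^3]\oplus\bigoplus_H\Q[\wh H].
$$
The space $\cN\times\cN$ is obtained from $\cP$ by attaching the products
$H\times gH'$ and $gH'\times H$ along their boundaries. Hence
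$H_k(\cN\times\cN,\cP)=0$ for $k\le3$, which proves the first assertion.

The group $H_4(\cN\times\cN,\cP)$ is spanned by products $\delta\times\delta'$
and $\delta'\times\delta$. Here $\delta$ belongs to an invariant system of
disjoint meridian disks of the $H$, and $\delta'$ is a properly embedded
surface in some $H'$, bounded by a parallel copy of one of these meridians.
Such products miss all the $\Gamma_g$, so every $U_g$ vanishes on their
boundaries. Now $H_3(\cP)$ is spanned by these boundaries and by the classes
$\zeta\times p$ and $p\times\zeta$ with $\zeta\in H_3(\cN)$. On the latter,
$U_g$ gives the coefficient of $[S^3]$ in $\zeta$, up to a sign independent of
$g$. Since $\sum a_g=0$, Claim 1 follows.

\medskip
By Claim 1 there are cochains $\eta_a$ on $\cP$, linear in $a\in I$, with
\begin{equation}\label{eq:eta}
  d\eta_a=\sum_ga_gU_g,\qquad
  \eta_a(\phi\times p)=\eta_a(p\times\phi)=0
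\end{equation}
for all $2$-cycles $\phi$ in the tori $\wh H$. The sets $\wh H\times\cN_0$ and
$\cN_0\times\wh H$ miss the graphs, so $\eta_a$ is closed on them. The second
condition therefore holds for every $p\in\cN_0$.

\medskip
{\bf Claim 2. }{\em If $a_g=0$, then $\eta_a$ is exact on $O_g$.}

\smallskip
It is closed on $O_g$, and $H_2(O_g)$ is spanned by the graphs of $g$ over
$2$-cycles $\phi$ in the tori $\wh H$. Let $\Delta\supset H$ be the lift of the
ball containing $A$ or $B$. Set $\Delta_0:=\Delta\setminus\inn H$ and
$\Delta':=\Delta_0\cup H'$. The subspace
$$
  \cP_H:=(\Delta\times g\Delta)\cup(\Delta'\times g\Delta')\subset\cP
$$
misses $\Gamma_h$ for $h\ne g$, so $\eta_a$ is closed on it. Both $\Delta$ and
$\Delta'$ are acyclic. Hence the Mayer--Vietoris boundary map
$H_2(\cP_H)\to H_1(\Delta_0\times g\Delta_0)$ is an isomorphism. It sends the
graph over $\phi$ to the graph over a $1$-cycle $\gamma$, and the latter is
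homologous to $\gamma\times gp+p\times g\gamma$ for $p\in\Delta\cap\cN_0$. So
the graph over $\phi$ is homologous in $\cP_H$ to
$\phi\times gp+p\times g\phi$. By \eqref{eq:eta}, $\eta_a$ vanishes on it. This
proves Claim 2.

\medskip
For each $g$, choose $b\in I$ with $b_g=1$ and put $\theta_g:=\eta_b|_{O_g}$.
By Claim 2, $\eta_a-a_g\theta_g$ is exact on $O_g$. After changing $\eta_a$ by
a coboundary, we may thus assume that $\eta_a=a_g\theta_g$ on every $O_g$.
These data restrict to a propagator for each $\Sigma_S$.

Triangulate $\cN$ finely, with all $H$ and $H'$ as subcomplexes, and let $n_S$
be the simplicial fundamental cycle of $\Sigma_S$. Removing from
$n_S\times n_S$ the products of simplices that meet a graph gives a truncated
fundamental chain $c_S$. Let $t_A$ and $t_B$ be the sums of the fundamental
cycles of the tori $\wh H$ over the lifts of $A$ and of $B$. Then $n_S$ is
obtained from $n_\emptyset$ by adding $t_A$ if $A\in S$, and $t_B$ if $B\in S$.
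Consequently
$$
  c_{\{A,B\}}-c_{\{A\}}-c_{\{B\}}+c_\emptyset=t_A\times t_B+t_B\times t_A .
$$
By Lemma~\ref{lem:def}, it remains to evaluate $\eta_a^3$ on the right hand
side.

This cycle is a sum of products of two tori. On each product $\eta_a$ is
closed, and by \eqref{eq:eta} its class lies in $H^1\otimes H^1$. For
$1$-cycles $x,y$ in the two handlebodies, write $x$ as a boundary in $S^3$.
Then \eqref{eq:eta} gives
$$
  \eta_a(x\times y)=\pm\sum_ga_g\lk(gx,y),
$$
with a universal sign. By \eqref{eq:lk} and the symmetry of linking numbers,
$$
  \eta_a(u\alpha_i\times v\beta_j)=\pm m\,\delta_{ij}\,a_{vg_iu^{-1}},\qquad
  \eta_a(v\beta_j\times u\alpha_i)=\pm m\,\delta_{ij}\,a_{ug_i^{-1}v^{-1}}.
$$
The cube of a class in $H^1(T^3)\otimes H^1(T^3)$ evaluates to $\pm6$ times the
determinant of its matrix. The sign depends only on the product of the
orientation signs of the two bases, so it is the same for all our products.
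Summing over $u$ and $v$ gives the formula.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:infinite}]
Since $m$ is arbitrary, it suffices to show that $\tau$ is not diagonal.
Suppose that it is. Let $e_k$ denote the elementary symmetric polynomials in
the $a_g$. Averaging over left translations gives $\tau=c\sum a_g^3=3c\,e_3$ on
$I$ for some $c\in\Q$. So $e_1$ divides the cubic $\tau-3c\,e_3$. This cubic
has degree at most one in each variable. The quotient therefore has degree zero
in each variable, and being homogeneous of degree two it vanishes. Thus
$\tau=3c\,e_3$, and every $3$-element subset of $\pi$ has the form
$\{ug_iv\}_i$ or $\{ug_i^{-1}v\}_i$.

Colour a pair $\{g,h\}\subset\pi$ by the class of $g^{-1}h$ up to conjugation
and inversion. It follows that all triangles have the same colours, with the
same multiplicities. Let $f$ be the indicator function of one colour. Adding
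its sums over the triangles $xyz$, $xyw$ and subtracting those over $xzw$,
$yzw$ gives $f(xy)=f(zw)$. So disjoint pairs have the same colour. As
$|\pi|\ge5$, any two pairs are joined by a chain of successively disjoint
pairs, and there is only one colour.

The nontrivial elements of $\pi$ thus form either one conjugacy class or two
mutually inverse ones. The size of such a class divides both $|\pi|$ and
$|\pi|-1$. Hence $|\pi|\le3$, a contradiction.
\end{proof}

\section{Invariance under isomorphisms in the Fukaya category}\label{sec:inv}

In this section we prove Theorem~\ref{thm:inv}. From now on Liouville domains
carry a complex volume form, Lagrangians used as objects are exact, spin and
graded, and coefficients are integers unless indicated otherwise. We use the
following known results.
\begin{enumerate}[(F1)]
\item The Fukaya category of closed Lagrangians in a Liouville subdomain is a
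full subcategory of that of the ambient domain. Likewise, Floer cohomology can
be computed in a subdomain which contains all intersection points and outside
of which the Liouville form vanishes on the Lagrangians, with vanishing
primitives \cite[Lemma 7.2]{AS}.
\item Products of isomorphic Lagrangians are isomorphic in the Fukaya category
of the product. This follows from the K\"unneth embedding of \cite{GPS}.
\item Let $E$ and $D$ be closed Lagrangians which intersect cleanly, and
suppose that all disks with boundary on $E\cup D$ have symplectic area zero.
Identify closed tubular neighbourhoods of $E\cap D$ in $E$ and in $D$ with one
disk bundle $\nu$. Then, for suitable gradings, the full subcategory on $E$ and
$D$ is quasi-equivalent to the dg category of simplicial cochains
\begin{align*}
  \Hom(E,E)&=C^*(E),& \Hom(E,D)&=C^*(\nu),\\
  \Hom(D,D)&=C^*(D),& \Hom(D,E)&=C^*(\nu,\p\nu).
\end{align*}
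Compositions are given by restriction, cup product and extension by zero. This
is Abouzaid's topological model \cite{AbPlumb}. If $D$ is disconnected, the
equivalence respects the decomposition into components.
\end{enumerate}

We also need a standard construction \cite[\S2]{EGL}. Suppose that a compact
manifold $V$ is built by attaching handles to a closed Legendrian submanifold
in the boundary of a Liouville domain. Attaching the corresponding Weinstein
handles to the domain extends the Legendrian by a Lagrangian copy of $V$, on
which the Liouville form vanishes. We call this {\em attaching $T^*V$}.

\medskip
{\bf Closing up the graphs. }
Let $Z$ and $\Sigma$ be as in Theorem~\ref{thm:inv}. By Poincar\'e duality,
$[\Sigma]$ vanishes in $H_3(Z,\p Z;\Q)$. So a nonzero multiple of it comes from
a class in $H_3(\p Z)$, which is dual to some $\beta\in H^2(\p Z)$. The
manifold $Z$ is spin, and $\Omega_5^{\rm Spin}(\mathbb{CP}^\infty)=0$
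\cite{Sto}. Hence $\p Z$ is the spin boundary of a manifold $V$, without closed
components, over which $\beta$ extends. The dual of the extension is a relative
$4$-cycle in $V$. It follows that $Z\cup V$ is a closed spin manifold with
\begin{equation}\label{eq:null}
  [\Sigma]=0\in H_3(Z\cup V;\Q).
\end{equation}

Let $Z^-$ denote $Z$ with the Liouville form negated. In the product of the
completions of $Z$ and $Z^-$, the graphs of the elements $g\in\pi$ are disjoint
Lagrangians on which the Liouville form vanishes. They have constant phase for
the product of an invariant complex volume form with its conjugate. Take a
Liouville domain with this completion which contains $\Sigma^2$ and
$(\Sigma')^2$ in its interior. It meets each graph in a copy of $Z$. Attach a
copy of $T^*V$ along the boundary of each graph, and extend the volume form by
the canonical one.

We obtain a Liouville domain $T$ containing disjoint closed Lagrangians
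$D_g\cong Z\cup V$, for $g\in\pi$, which are exact, spin and graded. Let $D$ be
their union.

\medskip
{\bf The mapping cone. }
The Lagrangian $E:=\Sigma^2\subset T$ meets $D_g$ cleanly along the connected
manifold $\Gamma_g$. The group $H_1(E\cup D)$ is generated by $H_1(D)$, so the
area hypothesis of (F3) holds. We grade the $D_g$ as in (F3), and write
$\nu=\bigcup\nu_g$. Set
$$
  K_g:=D_g\setminus\inn\nu_g,\qquad
  P:=(E\setminus\inn\nu)\cup\bigcup_gK_g .
$$
Let $x:E\to D$ be the morphism $1\in C^0(\nu)$. Its components generate the
groups $HF^0(E,D_g)\cong\Z$. Define a twisted complex $Q$ by the exact triangle
\begin{equation}\label{eq:triangle}
  D[-1]\xrightarrow{\ i\ }Q\xrightarrow{\ q\ }E\xrightarrow{\ x\ }D .
\end{equation}

\begin{lem}\label{lem:cone}
There is a ring isomorphism $H^*\End(Q)\cong H^*(P)$, and there are
isomorphisms $H^*\Hom(D_g[-1],Q)\cong H^*(K_g)$. Under these,
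\begin{enumerate}[\rm (1)]
\item precomposition with the $g$-th component of $i$ is the restriction map
$H^*(P)\to H^*(K_g)$;
\item postcomposition with $q$, as a map $H^2(K_g)\to HF^3(D_g,E)\cong\Z$, is
evaluation on the meridian up to sign.
\end{enumerate}
\end{lem}

\begin{proof}
In the model (F3), an endomorphism of degree $k$ of $Q=E\oplus D[-1]$ has
components
$$
  \alpha\in C^k(E),\quad\beta\in C^k(D),\quad\mu\in C^{k-1}(\nu),\quad
  \rho\in C^{k+1}(\nu,\p\nu).
$$
The differential is the sum of the internal one and the commutator with $x$. Up
to signs, the latter adds $(\alpha-\beta)|_\nu$ to $d\mu$, and adds the
extensions of $\rho$ by zero to $d\alpha$ and $d\beta$.

The elements with $\mu=0$ and $\alpha|_\nu=\beta|_\nu$ form a dg subalgebra
$\mathcal B$. The quotient $\End(Q)/\mathcal B$ is the cone of the identity of
$C^*(\nu)$, so the inclusion is a quasi-isomorphism. For an element of
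$\mathcal B$, the pair $(\alpha,\beta)$ is a cochain on $E\cup_\nu D$.
Restricting it to $P\subset E\cup_\nu D$ and forgetting $\rho$ defines a
surjection of dg algebras $\mathcal B\to C^*(P)$. Its kernel is the cone of the
identity of $C^*(\nu,\p\nu)$. This gives the ring isomorphism.

Similarly, $\Hom(D_g[-1],Q)$ consists of pairs $(\beta,\rho)$ and is the cone
of the extension map $C^*(\nu_g,\p\nu_g)\to C^*(D_g)$. Restricting $\beta$ is a
quasi-isomorphism to $C^*(K_g)$, and (1) follows. Composition with $q$ extracts
$\rho$. It therefore induces, up to sign, the connecting homomorphism
$H^2(K_g)\to H^3(D_g,K_g)=H^3(\nu_g,\p\nu_g)$. This proves (2).
\end{proof}

\begin{rem}
Geometrically, $P$ is the Lagrangian surgery of $E$ and $D$. Surgery between
the diagonal and the square of a Lagrangian sphere was used by Mak and Wu
\cite{MW} to study Dehn twists.
\end{rem}

\begin{proof}[Proof of Theorem~\ref{thm:inv}]
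By (F1) and (F2), the Lagrangian $E':=(\Sigma')^2$ can be graded so that it is
isomorphic to $E$ in the Fukaya category of $T$. Define $K_g'$, $P'$, $x'$ and
$Q'$ as above, using the same Lagrangians $D_g$. The isomorphism matches the
components of $x$ and $x'$ up to sign, since they generate infinite cyclic
groups. These signs can be absorbed by automorphisms $\pm1$ of the $D_g$. Thus
the triangles \eqref{eq:triangle} for $E$ and $E'$ are isomorphic.

By Lemma~\ref{lem:cone}, we obtain a ring isomorphism $\Psi:H^*(P)\to H^*(P')$
and isomorphisms $\psi_g:H^2(K_g)\to H^2(K'_g)$ compatible with restriction.
Moreover, $\psi_g$ multiplies values on the meridian by a sign $\eps_g$. As we
work over $\Z$, the map $\Psi$ preserves the generator of $H^6$ up to sign.

Now pass to rational coefficients. By \eqref{eq:null} there are classes
$\kappa_g\in H^2(K_g;\Q)$ of value $1$ on the meridian. So the
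$(K_g,\kappa_g)$ are caps for $\Sigma$, and the $(K'_g,\eps_g\psi_g\kappa_g)$
are caps for $\Sigma'$. Let $\omega_a$ and $\omega'_a$ be the associated
classes. The values of $\Psi(\omega_a)$ on the meridians are $\eps_ga_g$. By
\eqref{eq:I} they sum to zero for every $a\in I$, so all $\eps_g$ are equal.
Hence $\Psi(\omega_a)=\pm\omega'_a$, and
$$
  \la\omega_a^3,[P]\ra=\pm\la(\omega'_a)^3,[P']\ra
$$
with a sign independent of $a$.
\end{proof}

\section{The plus construction for Weinstein domains}\label{sec:plus}

We now construct the domains of Theorem~\ref{thm:main}. A tilde denotes the
universal cover.

\begin{thm}\label{thm:plus}
Let $N=S^3/\pi$ be a spherical $3$-manifold and $\Sigma$ an admissible
$\pi$-sphere. Then there exist a Weinstein domain $X$, and a domain $Y$
obtained from $X$ by attaching one critical handle with cocore $C$, such that:
\begin{enumerate}[\rm (a)]
\item $X$ is diffeomorphic to $D^*N$, by a map respecting the homotopy classes
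of almost complex structures;
\item $\W(X)$ and $\W(\wt X)$ are each generated by one object, with
endomorphism algebra $C_{-*}(\Omega N)$ and $C_{-*}(\Omega S^3)$ respectively;
\item $\Sigma$ embeds equivariantly as a Lagrangian in $\wt Y$, and
$HF^*(\wt C,\Sigma)=0$ for every lift $\wt C$ of $C$;
\item $[\Sigma]$ generates the image of $H_3(\wt X)\to H_3(\wt Y)$, and has
intersection number zero with every class in $H_3(\wt Y)$.
\end{enumerate}
\end{thm}

We localize the category by removing a Lagrangian disk, and then repair the
topology with flexible handles. Lazarev and Sylvan \cite{LS} used this
procedure to invert primes, with disks taken from \cite{AS2}. Here we invert a
matrix over a group ring. The required disk is a Lagrangian handlebody
completed by subcritical handles.

The proof relies on three facts.
\begin{enumerate}[(W1)]
\item If $Y$ is obtained from a Weinstein domain $X$ by attaching Weinstein
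handles, then $\W(X)$ is the quotient of $\W(Y)$ by the cocores of the critical
ones \cite{GPS}. In particular, subcritical handles do not change $\W$.
\item Handles attached along a loose Legendrian link have cocores isomorphic to
zero, so they do not change $\W$ either (see \cite{BEE,LS}).
\item For a closed connected spin manifold $M$, a cotangent fibre generates
$\W(D^*M)$, and its endomorphism algebra is $R:=C_{-*}(\Omega M)$. For a local
system $V$ on $M$ of any rank, the module $CF^*(-,(M,V))$ corresponds to $V$,
regarded as an $R$-module in one degree \cite{AbFibre,AbLoops,AbNearby}. By
(W1) and (F1), this remains true after attaching subcritical handles.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:plus}]
Set $M:=\Sigma/\pi$, and let $G:=\pi_1\Sigma\subset\pi_1M$. Let $f:M\to N$ be
induced by the equivariant map of degree one. Fix a spin structure on $M$.

\medskip
{\em Step 1: A matrix.}
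Let $s_1,\dots,s_r$ generate $G$, and let $\mathfrak a\subset\Z[G]$ be the
augmentation ideal. Since $G$ is perfect, $\mathfrak a=\mathfrak a^2$. So there
are $b_{ij}\in\mathfrak a$ with
$$
  s_i-1=\sum_jb_{ij}(s_j-1).
$$
Set $J:=(\delta_{ij}-b_{ij})$. For every $\Z[G]$-module $V$,
\begin{equation}\label{eq:J}
  J:V^r\to V^r\text{ is bijective}\iff G\text{ acts trivially on }V.
\end{equation}
Indeed, the column $((s_j-1)v)_j$ lies in the kernel of $J$ for each $v\in V$.
Conversely, $J$ is the identity if $G$ acts trivially.

\medskip
{\em Step 2: A handlebody.}
Write each entry of $J$ as a sum of monomials $\pm s$ with $s\in G$. By
inserting cancelling pairs, arrange that every entry contains each of
$1,s_1,\dots,s_r$ and has at least three terms.

Take $2r$ annuli with cores $x_1,\dots,x_r,y_1,\dots,y_r$. For each monomial of
$J_{ij}$, plumb the annuli of $y_i$ and $x_j$ once, with the sign of the
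monomial as intersection sign. This gives an oriented surface $S$. Let $U$ be
obtained from $S\times[-1,1]$ by attaching $2$-handles along the
$x_j\times\{-1\}$ and the $y_i\times\{1\}$. Let $\p_-U$ be the part of $\p U$
below $\p S\times\{0\}$.

The manifold $U$ is a union of $2r$ balls, overlapping in one cube for each
monomial. So it is a connected handlebody of some genus $\gamma\ge2$. Embed it
in $M$, with the centres of the balls near the base point, so that the edge of
its spine belonging to $\pm s$ represents $s$. Then $\pi_1U$ has image $G$.
Relative to $\p_-U$, it consists of $1$-handles with belt circles $x_j$ and
$2$-handles attached along the $y_i$. Thus for any local system $V$ on $M$,
\begin{equation}\label{eq:U}
  C^*(U,\p_-U;V)\simeq\bigl(V^r\xrightarrow{\ J\ }V^r\bigr),
\end{equation}
in degrees $1$ and $2$.

We also embed $U$ in a ball $B^3$, in such a way that $B^3$ is obtained from
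$U$ by attaching $\gamma$ two-handles. Twists along meridian disks act
transitively on the spin structures of $U$. So we can assume that $B^3$ and $M$
induce the same one.

\medskip
{\em Step 3: A Lagrangian disk.}
Let $Z_0$ be the Weinstein domain $T^*U$, built from one $0$-handle and
$\gamma$ one-handles, and let $U_0$ be its zero section. Choose a function
$k_0$ on $\p U$ with $0$ as a regular value and $\{k_0\le0\}=\p_-U$. Near
$\p U_0$, the contact boundary is modelled on the $1$-jet space of $\p U$. The
cone over the $1$-jet of $k_0$ is the graph of $d(tk_0)$, where $t$ is the
radial coordinate. Extend $tk_0$ to a Morse function $k$ on $U$, scale it to be
small, and let $U_1\subset Z_0$ be the graph of $dk$.

The Legendrians $\p U_0$ and $\p U_1$ are disjoint. By Floer's theorem, the
Floer cohomology of $U_0$ and $U_1$ is the Morse cohomology of $\pm k$ (compare
\cite[\S2.1]{LS}). Replacing $k$ by $-k$ if necessary, we have up to a shift
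\begin{equation}\label{eq:HF}
  HF^*(U_0,(U_1,V))\cong H^*(U,\p_-U;V).
\end{equation}

Let $Y_0$ be obtained from $Z_0$ by attaching $T^*(M\setminus\inn U)$ along
$\p U_1$, and $T^*(B^3\setminus\inn U)$ along $\p U_0$. The complex volume form
extends over both pieces. The domain $Y_0$ contains the Lagrangians
$$
  M=U_1\cup(M\setminus\inn U),\qquad C:=U_0\cup(B^3\setminus\inn U).
$$
We will use two descriptions of $Y_0$.
\begin{enumerate}[(i)]
\item Scaling $k$ to zero shows that the first attachment produces $D^*M$, up
to Weinstein homotopy, with $M$ as its zero section. So $Y_0$ is obtained from
$D^*M$ by attaching $\gamma$ subcritical $2$-handles. These kill $G$, so
$\pi_1Y_0=\pi$.
\item The Liouville field is tangent to the disk $C$. By
\cite[Proposition 2.3]{EGL}, after a Weinstein homotopy $Y_0$ is obtained from
a Weinstein domain $X_0$ by attaching one critical handle with cocore $C$. Let
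$\Lambda\subset\p X_0$ be its attaching sphere.
\end{enumerate}
By (F1), \eqref{eq:U} and \eqref{eq:HF}, the group $HF^*(C,(M,V))$ is the
cohomology of $J:V^r\to V^r$. The preimage of $M$ in $\wt Y_0$ is $\Sigma$, and
the same computation with $V=\Z$ gives
\begin{equation}\label{eq:orth}
  HF^*(\wt C,\Sigma)=0\quad\text{for every lift $\wt C$ of $C$.}
\end{equation}

\medskip
{\em Step 4: The category of $X_0$.}
By (i) and (W3), the modules over $\W(Y_0)$ are the dg modules over
$R=C_{-*}(\Omega M)$. By (ii) and (W1), the modules over $\W(X_0)$ form the
full subcategory of those $\cM$ with $\Hom_R(C,\cM)\simeq0$.

The algebra $R$ lives in nonpositive degrees, and $C$ is a finite twisted
complex. So there is a convergent spectral sequence from
$H^p\Hom_R(C,H^q\cM)$ to $H^*\Hom_R(C,\cM)$. By Step 3 it occupies two adjacent
columns, and hence degenerates. In view of \eqref{eq:J}, the modules over
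$\W(X_0)$ are therefore exactly the $R$-modules on whose cohomology $G$ acts
trivially.

Now set $R^+:=C_{-*}(\Omega N)$. The homotopy fibre of $f$ is that of the
homology equivalence $\Sigma\to S^3$. It is acyclic, because $S^3$ is simply
connected. The derived tensor product $R^+\otimes_RR^+$ computes the chains on
the product of this fibre with $\Omega N$, so it is quasi-isomorphic to $R^+$.
Restriction from $R^+$-modules to $R$-modules is thus fully faithful. Its image
is closed under limits, colimits and extensions, and contains all
$\Z[\pi]$-modules. Using truncations, we see that the image again consists
exactly of the modules on whose cohomology $G$ acts trivially.

The two subcategories agree, and so do the left adjoints of their inclusions.
One adjoint sends $R$ to the image of the cotangent fibre, which generates
$\W(X_0)$. The other sends $R$ to $R^+$. So the endomorphism algebra of this
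generator is $R^+$.

The same argument applies to $\wt X_0$. Indeed, $\wt Y_0$ is obtained from
$D^*\Sigma$ by attaching subcritical handles, and the lifts of $C$ correspond
to conjugates of $J$ under $\pi_1M$, each of which satisfies \eqref{eq:J}. Thus
$X_0$ has property (b).

\medskip
{\em Step 5: Flexible handles.}
By (i), we have $H_2(\wt Y_0)\cong\Z[\pi]^\gamma$ and
$H_3(\wt Y_0)=\Z[\Sigma]$. By (ii), there is an exact sequence
$$
  0\to H_3(\wt X_0)\to\Z[\Sigma]\to\Z[\pi]\to H_2(\wt X_0)\to\Z[\pi]^\gamma\to0 .
$$
The map to $\Z[\pi]$ records the intersection numbers of $\Sigma$ with the
lifts of $C$, and these vanish by \eqref{eq:orth}. Hence
$H_3(\wt X_0)=\Z[\Sigma]$, and $\pi_2X_0$ is a free $\Z[\pi]$-module with a
basis $[\Lambda],\lambda_1,\dots,\lambda_\gamma$.

The map $\pi_2(\p X_0)\to\pi_2X_0$ is onto, and $c_1(X_0)=0$. By the
$h$-principle for Legendrian immersions, general position and stabilization
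\cite[Chapter 7]{CE}, this basis is represented by a loose Legendrian link
$\Lambda_0,\dots,\Lambda_\gamma$ disjoint from $\Lambda$. We take $\Lambda_0$
homotopic to $\Lambda$ in $\p X_0$. Let $X$ and $Y$ be obtained from $X_0$ and
$Y_0$ by attaching handles along this link. Their first Chern classes vanish.
Property (b) follows from Step 4 and (W2), and (c) from \eqref{eq:orth} and
(F1).

We have $H_2(\wt X)=0$ and $H_3(\wt X)=H_3(\wt X_0)=\Z[\Sigma]$. The cores of
the handles on $\Lambda$ and $\Lambda_0$, together with a homotopy in $\p X_0$,
form a spherical $3$-cycle in $Y$. Its lifts and $[\Sigma]$ span $H_3(\wt Y)$.
The lifts miss the interior of $\wt X_0$, where $[\Sigma]$ can be represented,
and $[\Sigma]\cdot[\Sigma]=0$ by skew-symmetry. This proves (d).

\medskip
{\em Step 6: The diffeomorphism type.}
The map $f$ extends over $Y_0$. Its restriction to $X_0$ extends over $X$,
since $\pi_2N=0$. The resulting map $X\to N$ is an isomorphism on $\pi_1$ and
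on the homology of universal covers, so it is a homotopy equivalence. Changing
$\lambda_1,\dots,\lambda_\gamma$ by an invertible matrix changes its Whitehead
torsion by the class of this matrix, up to sign. Since $\pi$ is finite and
$\gamma\ge2$, the map $GL_\gamma(\Z[\pi])\to\mathrm{Wh}(\pi)$ is onto
\cite{Bass}. We choose the basis in Step 5 so that the equivalence is simple.

A homotopy inverse $N\to X$ is onto on $\pi_1$, and is therefore homotopic to
an embedding \cite{Hae}. Its normal bundle is spin of rank $3$, hence trivial.
All handles of $X$ have index at most $3$, so $\pi_1(\p X)=\pi$. The complement
of an open tubular neighbourhood of $N$ is thus an $s$-cobordism of dimension
$6$. It follows that $X\cong N\times D^3\cong D^*N$, and we may assume that the
diffeomorphism preserves orientations.

Both complex tangent bundles are trivial, because $c_1=0$. Their
trivializations differ by a map $N\to SO(6)$. After composing with a
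diffeomorphism $(x,v)\mapsto(x,\rho(x)v)$, for a suitable $\rho:N\to SO(3)$,
this map is trivial on $\pi_1$. It is then null-homotopic on the $2$-skeleton.
Since $\pi_3(SO(6)/U(3))=0$, the two almost complex structures are homotopic.
This proves (a).
\end{proof}

\section{Distinguishing the Weinstein structures}\label{sec:proof}

In this section we prove Theorem~\ref{thm:main} from the Introduction. The
isomorphisms needed for Theorem~\ref{thm:inv} come from the next lemma. Its
proof is the truncation argument familiar from work on nearby Lagrangians
\cite{FSS,AbNearby}.

\begin{lem}\label{lem:unique}
Let $X$ be as in Theorem~\ref{thm:plus}, and let $Z$ be obtained from $\wt X$
by attaching critical handles. Let $L,L'\subset Z$ be closed connected
Lagrangians whose Floer cohomology with the cocore of each of these handles
vanishes. Then $L$ and $L'$ are isomorphic up to shift.
\end{lem}

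\begin{proof}
By the hypothesis, the quotient functor $\W(Z)\to\W(\wt X)$ of (W1) induces
quasi-isomorphisms on all morphism complexes with target $L$ or $L'$. So it
suffices to compare the corresponding perfect modules $\cM$ and $\cM'$ over
$C_{-*}(\Omega S^3)$. We have $H^*\End(\cM)=H^*(L)$. Since $L$ is closed,
$H^*(\cM)$ is a finitely generated abelian group.

Let $\mathbb K$ be a field, and let $p\le q$ be the extreme degrees in which
$\cM_{\mathbb K}:=\cM\otimes\mathbb K$ has cohomology. The algebra
$C_{-*}(\Omega S^3;\mathbb K)$ lives in nonpositive degrees and has
$H^0=\mathbb K$. So every linear map
$H^q(\cM_{\mathbb K})\to H^p(\cM_{\mathbb K})$, composed with the two
truncation maps, gives an endomorphism of $\cM_{\mathbb K}$ of degree $p-q$
which induces it. But $H^*\End(\cM_{\mathbb K})=H^*(L;\mathbb K)$ vanishes in
negative degrees and has rank one in degree zero. Hence $p=q$, and
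$H^*(\cM_{\mathbb K})$ has rank one.

This holds for every field, so $H^*(\cM)$ is $\Z$ in a single degree. Therefore
$\cM$ is a shift of the augmentation module $\Z$. The same is true of $\cM'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $N=S^3/\pi$. By the elliptization theorem, a $\pi$-sphere with finite
fundamental group is $S^3$ or the Poincar\'e sphere, and its quotient is a
spherical manifold with fundamental group of order at most $120|\pi|$. So these
$\pi$-spheres give only a finite set $\mathcal E\subset\cA(\pi)$ of values of
$\Theta$.

By Proposition~\ref{prop:infinite}, there are admissible $\pi$-spheres
$\Sigma_1,\Sigma_2,\dots$ whose invariants lie in distinct orbits of the finite
group $\{\pm1\}\times\mathrm{Aut}(\pi)$, none of which meets $\mathcal E$. Let
$X_j\subset Y_j$ and $C_j$ be given by Theorem~\ref{thm:plus} for $\Sigma_j$.
Parts (a) and (b) follow from that theorem and (W3).

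\smallskip
To prove (c), suppose that the completion of $X_j$ contains a closed connected
Lagrangian with finite fundamental group. Using the Liouville flow, we move it
into $X_j$. Each component $L$ of its preimage in $\wt X_j\subset\wt Y_j$ has
finite fundamental group, so it is exact, spin and gradable. It misses the
lifts of $C_j$. By Lemma~\ref{lem:unique}, it is isomorphic to $\Sigma_j$ up to
shift, and in particular it is a homology sphere. Disjoint closed Lagrangians
cannot be isomorphic, so the preimage is connected and $L$ is a $\pi$-sphere.
By Theorem~\ref{thm:plus}(d) we may apply Theorem~\ref{thm:inv} in $\wt Y_j$.
It gives $\Theta(\Sigma_j)=\pm\Theta(L)$, contrary to the choice of $\Sigma_j$.

\smallskip
To prove (d), suppose that $X_i$ and $X_j$ are deformation equivalent. Then
their completions are related by an exact symplectomorphism which preserves the
Liouville forms outside a compact set \cite[Proposition 11.8]{CE}. Use it to
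carry the attaching sphere of the handle of $Y_j$ to $\p X_i$. After a small
Legendrian isotopy, this sphere is disjoint from the attaching sphere for
$Y_i$. Attach both handles to $X_i$, and let $Z$ be the universal cover of the
result.

Then $Z$ is a $\pi$-domain containing $\wt Y_i$ and, up to deformation,
$\wt Y_j$. So it contains $\Sigma_i$ and $\Sigma_j$ as invariant Lagrangians,
where the action on $\Sigma_j$ may be changed by an automorphism of $\pi$. The
sphere $\Sigma_i$ misses the lifts of $C_j$, and its Floer cohomology with the
lifts of $C_i$ vanishes by Theorem~\ref{thm:plus}(c) and (F1). The same holds
with $i$ and $j$ exchanged. By Lemma~\ref{lem:unique}, $\Sigma_i$ and
$\Sigma_j$ are isomorphic up to shift.

Since $H_2(\wt X_i)=0$, the group $H_3(Z)$ is spanned by $H_3(\wt Y_i)$ and
$H_3(\wt Y_j)$. By Theorem~\ref{thm:plus}(d) we have
$[\Sigma_i]=\pm[\Sigma_j]$, and this class has intersection number zero with
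both subgroups. Theorem~\ref{thm:inv} now shows that $\Theta(\Sigma_i)$ and
$\Theta(\Sigma_j)$ lie in the same orbit of
$\{\pm1\}\times\mathrm{Aut}(\pi)$. Hence $i=j$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AbPlumb} M. Abouzaid, {\it A topological model for the Fukaya
categories of plumbings}, J. Differential Geom. {\bf 87} (2011), 1--80.

\bibitem{AbFibre} M. Abouzaid, {\it A cotangent fibre generates the Fukaya
category}, Adv. Math. {\bf 228} (2011), 894--939.

\bibitem{AbLoops} M. Abouzaid, {\it On the wrapped Fukaya category and based
loops}, J. Symplectic Geom. {\bf 10} (2012), 27--79.

\bibitem{AbNearby} M. Abouzaid, {\it Nearby Lagrangians with vanishing Maslov
class}, Invent. Math. {\bf 189} (2012), 251--313.

\bibitem{AbExotic} M. Abouzaid, {\it Framed bordism and Lagrangian embeddings
of exotic spheres}, Ann. of Math. {\bf 175} (2012), 71--185.

\bibitem{AK} M. Abouzaid and T. Kragh, {\it Simple homotopy equivalence of
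nearby Lagrangians}, Acta Math. {\bf 220} (2018), 207--237.

\bibitem{AS} M. Abouzaid and P. Seidel, {\it An open string analogue of Viterbo
functoriality}, Geom. Topol. {\bf 14} (2010), 627--718.

\bibitem{AS2} M. Abouzaid and P. Seidel, {\it Altering symplectic manifolds by
homologous recombination}, arXiv:1007.3281.

\bibitem{AxS} S. Axelrod and I. Singer, {\it Chern--Simons perturbation theory
II}, J. Differential Geom. {\bf 39} (1994), 173--213.

\bibitem{Bass} H. Bass, {\it $K$-theory and stable algebra}, Publ. Math. IH\'ES
{\bf 22} (1964), 5--60.

\bibitem{BC} R. Bott and A. Cattaneo, {\it Integral invariants of
$3$-manifolds II}, J. Differential Geom. {\bf 53} (1999), 1--13.

\bibitem{BEE} F. Bourgeois, T. Ekholm and Y. Eliashberg, {\it Effect of
Legendrian surgery}, Geom. Topol. {\bf 16} (2012), 301--389.

\bibitem{CDGG} B. Chantraine, G. Dimitroglou Rizell, P. Ghiggini and
R. Golovko, {\it Geometric generation of the wrapped Fukaya category of
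Weinstein manifolds and sectors}, arXiv:1712.09126.

\bibitem{CE} K. Cieliebak and Y. Eliashberg, {\it From Stein to Weinstein and
Back}, Colloquium Publications {\bf 59}, Amer. Math. Soc. (2012).

\bibitem{CFL} K. Cieliebak, K. Fukaya and J. Latschev, {\it Homological algebra
related to surfaces with boundary}, arXiv:1508.02741.

\bibitem{CV} K. Cieliebak and E. Volkov, {\it Chern--Simons theory and string
topology}, arXiv:2312.05922.

\bibitem{EGL} Y. Eliashberg, S. Ganatra and O. Lazarev, {\it Flexible
Lagrangians}, Int. Math. Res. Not. (2020), 2408--2435.

\bibitem{Fuk} K. Fukaya, {\it Morse homotopy and Chern--Simons perturbation
theory}, Comm. Math. Phys. {\bf 181} (1996), 37--90.

\bibitem{FSS} K. Fukaya, P. Seidel and I. Smith, {\it Exact Lagrangian
submanifolds in simply-connected cotangent bundles}, Invent. Math. {\bf 172}
(2008), 1--27.

\bibitem{Gan} S. Ganatra, {\it Symplectic cohomology and duality for the
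wrapped Fukaya category}, arXiv:1304.7312.

\bibitem{GPS} S. Ganatra, J. Pardon and V. Shende, {\it Sectorial descent for
wrapped Fukaya categories}, J. Amer. Math. Soc. {\bf 37} (2024), 499--635.

\bibitem{Hae} A. Haefliger, {\it Plongements diff\'erentiables de vari\'et\'es
dans vari\'et\'es}, Comment. Math. Helv. {\bf 36} (1961), 47--82.

\bibitem{KL} D. Karabas and S. Lee, {\it Homotopy colimits of dg categories and
Fukaya categories}, arXiv:2109.03411.

\bibitem{Kim} Y. Kim, {\it Simple homotopy theory for Fukaya categories},
arXiv:2509.05856.

\bibitem{KW} H. Kodani and T. Watanabe, {\it Theta-invariants of
$\Z\pi$-homology equivalences to spherical $3$-manifolds}, arXiv:2507.12121.

\bibitem{KT} G. Kuperberg and D. Thurston, {\it Perturbative $3$-manifold
invariants by cut-and-paste topology}, arXiv:math/9912167.

\bibitem{LS} O. Lazarev and Z. Sylvan, {\it Prime-localized Weinstein
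subdomains}, Geom. Topol. {\bf 27} (2023), 699--737.

\bibitem{Les} C. Lescop, {\it Splitting formulae for the
Kontsevich--Kuperberg--Thurston invariant of rational homology $3$-spheres},
arXiv:math/0411431.

\bibitem{MW} C. Y. Mak and W. Wu, {\it Dehn twist exact sequences through
Lagrangian cobordism}, Compos. Math. {\bf 154} (2018), 2485--2533.

\bibitem{MS} E. Murphy and K. Siegel, {\it Subflexible symplectic manifolds},
Geom. Topol. {\bf 22} (2018), 2367--2401.

\bibitem{Sto} R. Stong, {\it Notes on Cobordism Theory}, Princeton University
Press (1968).

\bibitem{Wit} E. Witten, {\it Chern--Simons gauge theory as a string theory},
The Floer Memorial Volume, Progr. Math. {\bf 133}, Birkh\"auser (1995),
637--678.

\end{thebibliography}

\end{document}
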